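\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corol}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand\Z{{\mathbb Z}}
\newcommand\Q{{\mathbb Q}}
\newcommand\Lb{{\mathbb L}}
\newcommand\Oc{{\mathcal O}}
\newcommand\Ac{{\mathcal A}}
\newcommand\Bc{{\mathcal B}}
\newcommand\Cc{{\mathcal C}}
\newcommand\Dc{{\mathcal D}}
\newcommand\Hc{{\mathcal H}}
\newcommand\M{{\mathcal M}}
\newcommand\Pc{{\mathcal P}}
\newcommand\Rc{{\mathcal R}}
\newcommand\Tc{{\mathcal T}}
\newcommand\V{{\mathcal V}}
\newcommand\ch{\operatorname{ch}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\Pic{\operatorname{Pic}}
\newcommand\DT{\operatorname{DT}}
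\newcommand\SL{\operatorname{SL}}
\newcommand\mat[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}
\title[COUNTING STABLE SHEAVES ON ELLIPTIC THREEFOLDS]{COUNTING STABLE
SHEAVES ON ELLIPTIC CALABI-YAU THREEFOLDS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\to B$ be a Calabi-Yau threefold in Weierstrass form over a rational
surface, with Picard group generated by the section and the base. We give a
closed formula, in terms of curve counting, for the Donaldson-Thomas
invariants of stable sheaves on $X$ of any rank $r$ and any relative degree
$d$ prime to $r$, for polarizations with small fibres. For every class in the
base, the normalized curve counting series is a meromorphic function of $y$
over $\Q((q))$. Up to an explicit infinite product, the invariants of rank $r$
are the coefficients of the expansion of this same function along the circle
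$|y|=|q|^{a/r}$, where $ad\equiv-1$ modulo $r$. In particular, the invariants
of any one coprime rank and degree determine those of all the others.
\end{abstract}
\maketitle

\section{Elliptic threefolds and relative Fourier-Mukai transform}
\subsection{Introduction}

Stable bundles on elliptic Calabi-Yau manifolds are part of the data of a
compactification of the heterotic string (\cite{FMW}), and the relative
Fourier-Mukai transform is the main tool for constructing them. On an elliptic
surface it also describes their moduli. Hern\'andez Ruip\'erez and Mu\~noz
Porras \cite{HM} identified an open part of the moduli space in relative degree
zero with a compactified Jacobian of spectral covers. When the relative degree
is prime to the rank, the moduli space is birational to the product of a
Hilbert scheme of points and a Picard variety (\cite{Br1}, \cite{Y1}; see
\cite{Y2} for the corresponding wall crossing).

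On a Calabi-Yau threefold the moduli spaces may have many components, and the
basic question is to find their virtual number of points, the Donaldson-Thomas
invariant (\cite{Th}). In rank one this is a count of curves. In higher rank
much less is known. Bridgeland and Maciocia \cite{BM} identified certain
components of the moduli spaces on an elliptic threefold with moduli spaces of
rank one sheaves. Toda \cite{To2} proved a rationality theorem for the
dependence on the third Chern class. Feyzbakhsh and Thomas \cite{FT} showed,
under a hypothesis of Bogomolov-Gieseker type, that the invariants of higher
rank are universal functions of those of rank one, but these functions are not
explicit.

In this paper we find a closed formula for elliptic threefolds $p\colon X\to B$
in Weierstrass form. It holds for every rank $r$, every relative degree $d$
prime to $r$, and all values of the other Chern classes. Let $\Theta$ be the
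section and $F$ the fibre, and let $v(\eta,m,n)$ be the Chern character of the
ideal of a curve of class $\Theta\cdot p^\ast\eta+mF$ and Euler characteristic
$n$. Up to a twist from the base, every Chern character of rank $r$ and
relative degree $d$ is a Fourier-Mukai image $g\cdot v(\eta,m,n)$, with
$g=\mat radb\in\SL_2(\Z)$. We prove (Theorem \ref{th:main}) that there is a
meromorphic function $Z_\eta(y,q)$, \emph{independent of $g$}, such that
$$
\sum_{m,n}\DT(g\cdot v(\eta,m,n))\,q^my^n=[Z_\eta]_{a/r}\cdot
\prod_{\substack{n>0\\ rm+an\ge0}}(1-(-y)^nq^m)^{-n\,e(X)}\,.
$$
Here $e(X)$ is the topological Euler characteristic and $[Z_\eta]_t$ is the
expansion of $Z_\eta$ just inside the circle $|y|=|q|^t$. The case $g=1$ says
that $Z_\eta$ is the normalized curve counting series. Thus each of its other
expansions counts stable sheaves as well.

The first part collects the properties of the transform that we need, among
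them its action on Chern characters.

The second part deals with a fixed rank and relative degree. We show that
stability for a polarization with small fibres is stability on the generic
fibre, and we compare the count of stable sheaves with counts of certain
two-term complexes. The Hall algebra argument is that of Bridgeland \cite{Br2}
and Toda \cite{To2}. It shows that the series of a class and the series of the
dual class are two expansions of one function, whose denominator we bound in
terms of $\eta$ alone.

The third part relates different ranks. The transform does not preserve stable
sheaves in general. We prove that, composed with duality, it preserves our
complexes when $r$ and $d$ are positive and $r+d$ exceeds the degree of $\eta$.
The denominators of two consecutive terms of a Farey sequence of large order
satisfy this condition, so one can go from rank one to any rank along such a
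sequence. In rank one, complexes of this kind and a derived involution were
introduced by Oberdieck and Shen \cite{OS}, who used them to prove the elliptic
transformation law of $Z_\eta$ for reduced classes $\eta$. The interpretation
of wall crossing as re-expansion comes from Beentjes, Calabrese and Rennemo
\cite{BCR}, and in physics from the counting of dyons (see \cite{DMZ}).

We close with some consequences and examples. In particular the different
expansions need not coincide, so the formula is more than a relabelling of the
invariants of rank one.

In F-theory, $Z_\eta$ is, up to normalization, the elliptic genus of a string
obtained by wrapping a brane on a curve of class $\eta$. Huang, Katz and Klemm
\cite{HKK} conjectured that it is a meromorphic Jacobi form with poles at
torsion points. Our theorem gives a meaning to its Fourier coefficients in
every chamber, and its proof accounts for the poles on $|y|=|q|^{a/r}$ by
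modifications of sheaves of rank $r$ along curves. We neither use nor prove
modularity. We do not treat relative degrees that have a common factor with the
rank, and this excludes the bundles of degree zero and rank greater than one
considered in \cite{HM}.

\subsection{Preliminaries}

We work over $\mathbb C$. Let $B$ be a smooth projective rational surface and
$p\colon X\to B$ a flat projective morphism whose fibres are integral curves of
arithmetic genus one, with a section $\Theta$ contained in the smooth locus of
$p$. We assume that $X$ is \emph{smooth}, that $K_X$ is \emph{trivial}, and
that
$$
\Pic(X)=\Z\,\Theta\oplus p^\ast\Pic(B)\,.
$$
The general Weierstrass model over a del Pezzo surface is an example. We write
$c=c_1(B)$. Then $R^1p_\ast\Oc_X\simeq K_B\simeq\Oc_\Theta(\Theta)$, so that
$H^1(X,\Oc_X)=0$ and $\Theta^2=-\Theta\cdot p^\ast c$. Moreover
$p_\ast c_2(X)=12c$ (\cite{HM}, Proposition 1.1). We fix an ample divisor $A$
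on $B$ and an ample divisor $H$ on $X$ with $H\cdot F=1$.

Let $D(X)$ be the bounded derived category of coherent sheaves. We denote by
$E^\vee$ the derived dual of an object and by $\Hc^i(E)$ its cohomology
sheaves. A \emph{class} is an element of the numerical Grothendieck group
$N(X)$, which we identify with its Chern character. The \emph{type} of a class
$v$ is the pair $(r,d)=(\ch_0(v),\ch_1(v)\cdot F)$. The classes with
$\ch_0=\ch_1=0$ are
$$
w(\beta,m,n)=(0,0,\Theta\cdot p^\ast\beta+mF,n)\,,\qquad
\beta\in\Pic(B),\quad m,n\in\Z\,,
$$
and we put $v(\eta,m,n)=1-w(\eta,m,n)$.

Let $\Cc$ be the category of sheaves of dimension at most one, and
$\V\subset\Cc$ that of sheaves supported on finitely many fibres. Semistability
in $\Cc$ refers to the slope $\mu(G)=\chi(G)/(H\cdot\ch_2(G))$.
Zero-dimensional sheaves are semistable of slope $+\infty$. For a sheaf on a
fibre, $\mu$ is the degree divided by the rank. If $G$ is semistable of finite
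slope $\mu$, then $G^\vee[2]$ is a semistable sheaf of slope $-\mu$.

\subsection{The transform and the associated involution}

Let $\Phi$ be the relative Fourier-Mukai transform whose kernel is the
Poincar\'e sheaf
$$
\Pc=\mathcal I\otimes(\Oc_X(\Theta)\boxtimes\Oc_X(\Theta))\otimes K_B^{-1}
$$
on $X\times_BX$, where $\mathcal I$ is the ideal of the diagonal. It is an
autoequivalence of $D(X)$ which commutes with tensor products by complexes from
$B$, and $\Phi(\Oc_X)\simeq\Oc_\Theta\otimes p^\ast K_B[-1]$ (\cite{HM},
Propositions 1.6 and 1.8; \cite{BM}). Its effect on the sheaves of a fibre is
described in \cite{BK}, and passing to stable factors one obtains:

\begin{prop} Let $G\in\V$ be semistable of slope $\mu$. If $0<\mu\le+\infty$,
then $\Phi(G)$ is a semistable sheaf of slope $-1/\mu$. If $\mu\le0$, then
$\Phi(G)[1]$ is a semistable sheaf of slope $-1/\mu$, which means $+\infty$
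when $\mu=0$.
\label{p:fibre}
\qed\end{prop}

We define a contravariant functor by $\Psi(E)=\Phi(E)^\vee$. Since $\Pc$ is
symmetric and $K_X$ is trivial, Grothendieck duality gives
$\Phi(E^\vee)^\vee\simeq\Phi^{-1}(E)$. Hence $\Psi^2$ is isomorphic to the
identity.

\begin{corol} Let $G\in\V$ be semistable of slope $\mu$. There is a semistable
sheaf $G'\in\V$ of slope $1/\mu$ such that
\begin{enumerate}
\item $\Psi(G[-1])\simeq G'[-1]$ if $0\le\mu\le+\infty$;
\item $\Psi(G[-1])\simeq G'$ if $\mu<0$.\qed
\end{enumerate}
\label{c:fibre}
\end{corol}

\subsection{Topological invariants of the transforms}

For $E\in D(X)$ put $\rho=\ch(E|^{\mathbf L}_\Theta)$ and
$\delta=\ch(Rp_\ast E)$, both in $N(B)_\Q$. The map $E\mapsto(\rho,\delta)$
identifies $N(X)_\Q$ with $N(B)_\Q^2$. Indeed, the dimensions agree, and the
pull-backs from $B$ together with the complexes on $\Theta$ show that it is
surjective. Let $T$ be the tensor product by $\Oc_X(\Theta)$ and let
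$\lambda=\ch(K_B)$. The sheaf $\Pc$ is trivial along the section, and we know
$\Phi(\Oc_X)$, so that
\begin{equation}
\Phi(\rho,\delta)=(\delta,-\lambda\rho)\,,\qquad
T(\rho,\delta)=(\lambda\rho,\delta+\lambda\rho)\,.
\label{eq:action}
\end{equation}

\begin{prop} The group $\SL_2(\Z)$ acts on the set of classes modulo twists by
$\Pic(B)$, in such a way that $\mat01{-1}0$ acts as $\Phi$ and $\mat1011$ acts
as $T$. It acts in the standard way on types, regarded as columns, and for
$g=\mat radb$ one has
\begin{equation}
g\cdot(v-w(0,m,n))=g\cdot v-w(0,rm+an,dm+bn)\,.
\label{eq:shift}
\end{equation}
Every class of type $(r,d)$ is, up to such a twist, of the form
$g\cdot v(\eta,m,n)$.
\label{p:action}
\end{prop}
\begin{proof} By (\ref{eq:action}) we have $\Phi^2=-\lambda$ and
$(\Phi T)^3=-\lambda^3$ on $N(X)$. Multiplication by $\lambda$ is a twist, so
the defining relations of $\SL_2(\Z)$ hold modulo twists. The components of
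degree zero of $(\rho,\delta)$ form the type. For $w(0,m,n)$ the classes $\rho$
and $\delta$ are $m$ and $n$ times the class of a point, which gives
(\ref{eq:shift}). Finally, if $v$ has type $(r,d)$, then $g^{-1}\cdot v$ has
type $(1,0)$, and a twist makes its first Chern class zero.
\end{proof}

\begin{defin} Let $v$ be a class of rank $r$, with discriminant
$\Delta(v)=\ch_1(v)^2-2r\ch_2(v)$. The \emph{base class} $\eta(v)$ is defined
by
$$
2\eta(v)=p_\ast\Delta(v)-(r^2-1)c\,.
$$
\end{defin}

The base class of $v(\eta,m,n)$ is $\eta$, and
\begin{equation}
\eta(v-w(\beta,m,n))=\eta(v)+r\beta\,.
\label{eq:eta1}
\end{equation}
For a line bundle $M$ on $B$, Riemann-Roch gives
\begin{equation}
\chi(v,v\otimes p^\ast M)=(c-2\eta(v))\cdot M\,.
\label{eq:eta2}
\end{equation}
It follows that \emph{the base class is preserved by $\Phi$, by duality and by
twists by line bundles}.

\section{Moduli of generically stable sheaves and pairs}

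In the whole section $r>0$ and $d$ are \emph{coprime}.

\subsection{Generic stability and absolute stability}

A sheaf on $X$ of type $(r,d)$ is \emph{generically stable} if it is
torsion-free and its restriction to the generic fibre is stable.

\begin{lemma} The base class of a generically stable sheaf $E$ is
pseudo-effective.
\label{l:positive}
\end{lemma}
\begin{proof} Let $C$ be a general member of a very ample linear system on $B$.
The surface $S=p^{-1}(C)$ is smooth, and $E_S$ is torsion-free and stable on
the generic fibre of $S\to C$. By (\ref{eq:eta2}),
$$
\chi(E_S,E_S)-\chi(\Oc_S)=-2\eta(E)\cdot C\,.
$$
The left hand side is the Euler characteristic of the trace-free part of
$\Ext^\bullet(E_S,E_S)$. Since $K_S$ is trivial on the generic fibre, the
trace-free parts of $\Hom(E_S,E_S)$ and $\Hom(E_S,E_S\otimes K_S)$ vanish. By
Serre duality only $\Ext^1$ contributes, and so $\eta(E)\cdot C\ge0$.
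\end{proof}

Let $H_\tau=\Theta+p^\ast(\frac12c+\tau A)$, which is ample for $\tau\gg0$.
Polarizations with small fibres are also used in \cite{BM}. We need a bound for
$\tau$ that depends only on \emph{upper} bounds for the discriminant.

\begin{prop} Given $(r,d)$ and a constant $K$, there exists $\tau_0$ with the
following property. Let $E$ be a torsion-free sheaf of type $(r,d)$ with
$\Delta(E)\cdot H_0\le K$ and $\eta(E)\cdot A\le K$, and let $\tau\ge\tau_0$.
Then $E$ is slope semistable for $H_\tau$ if and only if it is generically
stable, and in that case it is slope stable.
\label{p:suitable}
\end{prop}
\begin{proof} We may assume that $r>1$. For a subsheaf $E'$ of rank $r'$, with
$0<r'<r$, write
$$
\xi=rc_1(E')-r'c_1(E)=kH_0+p^\ast D\,,\qquad 2D\in\Pic(B)\,.
$$
The integer $k$ is nonzero because $r$ and $d$ are coprime. Put
$\kappa=c^2/4$ and $W=\tau^2A^2$. From $H_0^2=\kappa F$ we get
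$$
\xi\cdot H_\tau^2=k(\kappa+W)+2\tau D\cdot A\,,\qquad
\xi^2\cdot H_\tau=k^2\kappa+D^2+2k\tau D\cdot A\,.
$$
We work on a half-line where $H_\tau$ is ample and
$\phi(\tau)=(\kappa+W)/\tau$ is increasing. Let $f(\tau)$ be the supremum, over
all $E'$, of
$$
\xi\cdot H_\tau^2/\tau=k\phi(\tau)+2D\cdot A\,.
$$
It is finite and is a convex function of $\phi$, so it is continuous in the
interior of the half-line. There the supremum is attained: finiteness of $f$ on
both sides of $\tau$ leaves only finitely many pairs of integers
$(k,2D\cdot A)$ with value above a given bound. If $E$ is generically stable,
then every $k$ is negative and $f\to-\infty$. Otherwise some $k$ is positive
and $f\to+\infty$. It is therefore enough to bound the zeroes of $f$.

If $f(\tau)=0$, there is a saturated $E'$ with $\xi\cdot H_\tau^2=0$ such that
$E'$ and $E/E'$ are slope semistable. The Bogomolov inequality for these two
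sheaves (see \cite{BS} for real polarizations) gives
$$
-\xi^2\cdot H_\tau\le r'(r-r')\,\Delta(E)\cdot H_\tau\,.
$$
The right hand side is bounded above by a linear function of $\tau$ which
depends only on $r$ and $K$. On the other hand $D^2\le(D\cdot A)^2/A^2$ by the
Hodge index theorem, whence
$$
-\xi^2\cdot H_\tau=k^2W-D^2\ge k^2\Big(W-\frac{(\kappa+W)^2}{4W}\Big)
\ge\frac{\tau^2A^2}2
$$
for large $\tau$. This bounds $\tau$.
\end{proof}

Thus the generically stable sheaves of class $v$ form a projective scheme
$\M(v)$. It is the moduli space of semistable sheaves for $H_\tau$,
$\tau\gg0$, and all its points are slope stable. Its \emph{Donaldson-Thomas
invariant} is
$$
\DT(v)=\deg[\M(v)]^{\rm vir}=e(\M(v),\nu)\,,
$$
the Euler characteristic weighted by the Behrend function $\nu$ (\cite{Th},
\cite{Be}). It does not change when $v$ is twisted by a line bundle.

We call a set of classes $w(\beta,m,n)$ \emph{admissible} if only finitely many
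$\beta$ occur below any given bound for $\beta\cdot A$, if $m$ is bounded below
for each $\beta$, and if $n$ is bounded below for each $(\beta,m)$. We write
$$
x^{w(\beta,m,n)}=u^\beta Q^mP^n\,.
$$
The series in these monomials with admissible support form a ring.

\begin{corol} Let $v$ be of type $(r,d)$. The set of those $w=w(\beta,m,n)$ for
which $\M(v-w)$ is nonempty is admissible.
\label{c:admissible}
\end{corol}
\begin{proof} The condition on $\beta$ follows from Lemma \ref{l:positive} and
(\ref{eq:eta1}). Fix $\beta$. Then $\Delta(v-w)\cdot H_0$ is $2rm$ plus a
constant. By Proposition \ref{p:suitable}, the sheaves with $m$ below a given
bound are all slope stable for one polarization, and the Bogomolov inequality
bounds $m$ from below. For fixed $(\beta,m)$, those with $n\le0$ form a bounded
family (\cite{La}, Theorem 4.4). Hence $n$ is bounded below.
\end{proof}

\subsection{Pairs}

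Let $\Ac\subset D(X)$ be the category of complexes $E$ with cohomology in
degrees $0$ and $1$ only, such that $\Hc^1(E)\in\Cc$ and $\Hc^0(E)$ has no
nonzero subsheaf in $\Cc$. It is a tilt of the category of sheaves, hence
abelian, and $\Cc[-1]$ is closed in $\Ac$ under subobjects, quotients and
extensions. We denote by $\Bc(r,d)$ the class of those $E\in\Ac$ for which
$\Hc^0(E)$ is generically stable of type $(r,d)$.

Put $s=d/r$. In what follows $\Tc$ is one of the four categories
$$
\Cc_{>s}\,,\qquad\Cc_{\ge s}\,,\qquad\V_{>s}\,,\qquad\V_{\ge s}\,,
$$
where the subscript is a condition on the slopes of all the Harder-Narasimhan
factors. Each of them contains the zero-dimensional sheaves and is closed under
quotients and extensions. The classes of its objects form an admissible set,
and each class is a sum of classes of nonzero objects in only finitely many
ways. The objects of a given class form a bounded family.

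\begin{defin} A \emph{$\Tc$-pair} of type $(r,d)$ is an object $E\in\Bc(r,d)$
such that $\Hc^1(E)\in\Tc$ and $\Hom(G[-1],E)=0$ for every $G\in\Tc$.
\end{defin}

\begin{lemma} Duality is a bijection between the $\Cc_{>s}$-pairs of type
$(r,d)$ and the $\Cc_{\ge-s}$-pairs of type $(r,-d)$.
\label{l:dual}
\end{lemma}
\begin{proof} For $E\in\Bc(r,d)$ there is a triangle
$$
\Hc^1(E)^\vee[1]\to E^\vee\to\Hc^0(E)^\vee\,.
$$
It shows that $E^\vee$ has cohomology in degrees $0$, $1$ and $2$, that
$\Hc^0(E^\vee)$ is generically stable, and that $\Hc^1(E^\vee)\in\Cc$. For a
point $x$ we have
$$
\Hom(\Oc_x[-1],E)=\Hom(\Hc^2(E^\vee),\Oc_x)\,,\qquad
\Hom(\Oc_x[-1],E^\vee)=0\,.
$$
So duality exchanges the objects of $\Bc(r,d)$ and of $\Bc(r,-d)$ that receive
no nonzero morphism from any $\Oc_x[-1]$. Such an object $E$ is a
$\Cc_{>s}$-pair if and only if, for all semistable $G$ of finite slope,
$\Hom(G[-1],E)=0$ when $\mu(G)>s$ and $\Hom(E,G[-1])=0$ when $\mu(G)\le s$. The
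dual of $G[-1]$ is $G'[-1]$, with $G'$ semistable of slope $-\mu(G)$, and the
statement follows.
\end{proof}

\begin{lemma}
\begin{enumerate}
\item An object $E\in\Ac$ lies in $\Bc(r,d)$ and has $\Hc^1(E)\in\Tc$ if and
only if there is an exact sequence
$$
0\to G[-1]\to E\to E'\to0
$$
in $\Ac$, where $G\in\Tc$ and $E'$ is a $\Tc$-pair of type $(r,d)$. The
sequence is unique.
\item Every endomorphism of a $\Tc$-pair is a scalar.
\item The $\Tc$-pairs of a given class form a bounded and constructible family.
For fixed $v$, the set of those $w$ for which there is a $\Tc$-pair of class
$v-w$ is admissible.
\end{enumerate}
\label{l:pairs}
\end{lemma}
\begin{proof} 1. Any exact sequence $0\to G[-1]\to E\to E'\to0$ with $G\in\Cc$
gives
$$
0\to\Hc^0(E)\to\Hc^0(E')\to G\to\Hc^1(E)\to\Hc^1(E')\to0\,.
$$
This proves the ``if'' part. Conversely, let $E\in\Bc(r,d)$. The torsion of
$\Hc^0(E')$ embeds in $G$, so it vanishes, and $\Hc^0(E')$ lies in the
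reflexive hull of $\Hc^0(E)$. An ascending chain of subobjects $G[-1]$
therefore gives ascending chains of subsheaves of that hull and of $\Hc^1(E)$,
and must stop. Hence there is a largest subobject in $\Tc[-1]$. It is the only
one whose quotient receives no nonzero morphism from $\Tc[-1]$.

2. After subtracting a scalar, an endomorphism of $E$ vanishes on the generic
fibre. Its image is then a subobject of rank zero, hence of the form $G[-1]$.
The sheaf $G$ is a quotient of $\Hc^1(E)$, so $G\in\Tc$ and $G=0$.

3. A pair $E$ is an extension of $\Hc^1(E)[-1]$ by $\Hc^0(E)$, so boundedness
and admissibility follow from Corollary \ref{c:admissible}. We can stratify the
base of a family so that the cohomology sheaves of $E$ and $E^\vee$ are flat.
The conditions on $\Hc^0(E)$ and $\Hc^1(E)$ are then open. By the proof of
Lemma \ref{l:dual}, the remaining condition for $\Tc=\Cc_{>s}$ is that
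$\Hc^2(E^\vee)=0$ and that $\Hc^1(E^\vee)$ has no pure quotient of slope $<-s$.
In the other three cases the inequality is not strict, or the quotient is
required to lie in $\V$, or both. Such quotients are bounded by Grothendieck's
lemma, so the condition is constructible.
\end{proof}

The simple complexes without negative self-extensions form an algebraic space
locally of finite type (\cite{In}, \cite{Li}), in which $\M(v)$ is open. We
denote by $\DT_\Tc(v)$ the Euler characteristic of the set of $\Tc$-pairs of
class $v$, weighted by the Behrend function of this space. Duality, $\Phi$ and
twists are automorphisms of the space, so they preserve the weights.

\subsection{Comparison of the invariants}

Let $N_w\in\Q$ be the Joyce-Song invariant that counts the semistable sheaves
in $\Cc$ of class $w$. It does not depend on the polarization (\cite{JS},
Theorem 6.16). Duality, and the twists by the polarizations $H$ and
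$H+p^\ast A$, then give, for $\beta\ne0$,
\begin{equation}
N_{w(\beta,m,n)}=N_{w(\beta,m,-n)}=N_{w(\beta,m,n+\beta\cdot A)}\,.
\label{eq:periodic}
\end{equation}
For the class of a nonzero sheaf in $\V$ one has
\begin{equation}
N_{w(0,m,n)}=-e(X)\sum_{j\mid\gcd(m,n)}\frac1{j^2}\,.
\label{eq:Nfibre}
\end{equation}
This is \cite{JS}, \S6.3 for $m=0$, and Proposition \ref{p:fibre} reduces the
general case to that one; see also \cite{To1}.

We fix a class $v$ of type $(r,d)$ and put
$$
k(w)=\chi(v,w)=r\ch_3(w)-\ch_1(v)\cdot\ch_2(w)\,,\qquad
\gamma_w=(-1)^{k(w)-1}k(w)N_w\,.
$$

\begin{prop} One has
$$
\sum_w\DT(v-w)\,x^w=\exp\Big(\sum\nolimits^\Tc \gamma_w\,x^w\Big)\cdot
\sum_w\DT_\Tc(v-w)\,x^w\,,
$$
where $\sum^\Tc$ runs over the classes of the nonzero semistable sheaves in
$\Tc$.
\label{p:wall}
\end{prop}
\begin{proof} We follow \cite{Br2} and \cite{To2}. The objects of $\Ac$ form an
open substack of the stack of complexes, so $\Ac$ has a motivic Hall algebra
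(\cite{To2}, \S2; this same category, shifted, is used in \cite{BCR}). The
product $f\ast f'$ parametrizes extensions with a subobject from $f$ and a
quotient from $f'$. Let $\Lb$ be the class of the affine line. An element is
\emph{regular} if it is a combination of classes of varieties over the stack,
with $\Lb$ and the classes of projective spaces allowed in the denominators. A
regular element has an Euler characteristic $I$, weighted by the Behrend
function of the stack. We use two theorems.
\begin{enumerate}
\item[(a)] If $f$ and $f'$ are regular, of classes $\alpha$ and $\alpha'$, then
$\{f,f'\}=(f\ast f'-f'\ast f)/(\Lb-1)$ is regular and
$$
I(\{f,f'\})=(-1)^{\chi(\alpha,\alpha')}\chi(\alpha,\alpha')\,I(f)I(f')
$$
(\cite{To2}, \S2).
\item[(b)] Let $\epsilon_\mu$ be the logarithm of the stack of objects $G[-1]$
with $G$ zero or semistable of slope $\mu$. The component of class $-w$ of
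$(\Lb-1)\epsilon_\mu$ is regular, and $I$ takes the value $-N_w$ on it
(\cite{JS}, \cite{Br2}).
\end{enumerate}

Let $\mathbf D$ and $\mathbf P$ be the sums, over all the classes $v-w$, of the
stacks of generically stable sheaves and of $\Tc$-pairs. Let $\mathbf T$ be the
stack of all objects of $\Tc[-1]$. By Lemma \ref{l:pairs},
$$
\mathbf D\ast\mathbf T=\mathbf T\ast\mathbf P\,,
$$
since both sides are the stack of those $E\in\Bc(r,d)$ with
$c_1(E)=\ch_1(v)$ and $\Hc^1(E)\in\Tc$. By admissibility, only finitely many
terms contribute to each class, here and below. The elements
$(\Lb-1)\mathbf D$ and $(\Lb-1)\mathbf P$ are regular because their objects are
simple, and $I$ takes on their components the values $-\DT$ and $-\DT_\Tc$.

The Harder-Narasimhan filtration writes $\mathbf T$ as an ordered product of
the elements $\exp(\epsilon_\mu)$; when $\Tc\subset\V$ we keep only the
components with $\beta=0$. Conjugation by $\exp(\epsilon_\mu)$ is the
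exponential of the operator $\{(\Lb-1)\epsilon_\mu,\ \cdot\ \}$. The Euler form
vanishes on $\Cc$, so that $\chi(-w,v-w')=k(w)$ for every $w'$. By (a) and (b),
this conjugation multiplies the generating series by the exponential of the sum
of the terms $\gamma_wx^w$ of slope $\mu$. The formula now follows from
$\mathbf D=\mathbf T\ast\mathbf P\ast\mathbf T^{-1}$.
\end{proof}

For $w=w(0,m,n)$ we have $k(w)=rn-dm$, which vanishes in slope $s$. Hence the
categories $\V_{>s}$ and $\V_{\ge s}$ give the same invariant. We denote it by
$$
z(v)=\DT_{\V_{>s}}(v)=\DT_{\V_{\ge s}}(v)\,.
$$
It does not change under twists by line bundles, since these shift $s$ and the
slopes in $\V$ by the same amount. Substituting (\ref{eq:Nfibre}) in
Proposition \ref{p:wall} we obtain:

\begin{corol} The series
$$
Z^+_v=\sum_{m,n}z(v-w(0,m,n))\,Q^mP^n
$$
lies in $\Q((P))((Q))$, and, writing $k=rn-dm$,
$$
\sum_{m,n}\DT(v-w(0,m,n))\,Q^mP^n=Z_v^+\cdot
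\prod_{m\ge0,\ k>0}(1-(-1)^kQ^mP^n)^{-k\,e(X)}\,.
$$
\label{c:product}
\qed\end{corol}

We also consider the series of the dual classes,
$$
Z^-_v=\sum_{m,n}z\big((v-w(0,m,n))^\vee\big)\,Q^mP^n\ \in\ \Q((P^{-1}))((Q))\,.
$$

\begin{prop} Let $Y=(-1)^rP$ and
$$
R=\prod_{1\le h\le\eta(v)\cdot A/r}(1-Y^h)^2\,.
$$
Then $R\,Z_v^+=R\,Z_v^-$, and this series lies in $\Q[P,P^{-1}]((Q))$.
\label{p:rational}
\end{prop}
\begin{proof} Write
$$
\sum_w\DT_{\Cc_{>s}}(v-w)\,x^w=\sum_\beta L_\beta\,u^\beta\,.
$$
By Lemmas \ref{l:dual} and \ref{l:pairs}, the exponent of $P$ is bounded on
both sides for each $(\beta,m)$. Thus $L_\beta\in\Q[P,P^{-1}]((Q))$. By Lemma
\ref{l:positive} and (\ref{eq:eta1}) the base class of a pair is
pseudo-effective, so $L_\beta=0$ unless $\eta(v)+r\beta$ is pseudo-effective.

For an effective class $\beta\ne0$ put
$$
S^+_\beta=\sum_{\mu(w)>s}\gamma_w\,Q^mP^n\,,\qquad
S^-_\beta=-\sum_{\mu(w)\le s}\gamma_w\,Q^mP^n\,,
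$$
where $w=w(\beta,m,n)$ runs over classes of sheaves. We claim that
\begin{equation}
Z_v^\pm=\sum_{j\ge0}\frac1{j!}\sum_{\beta_1,\dots,\beta_j}
L_{-\beta_1-\dots-\beta_j}\,S^\pm_{\beta_1}\cdots S^\pm_{\beta_j}\,.
\label{eq:polar}
\end{equation}
For the upper sign, compare Proposition \ref{p:wall} for $\Cc_{>s}$ and for
$\V_{>s}$, and take the coefficient of $u^0$. For the lower sign, do the same
with the class $v^\vee$ and the categories $\Cc_{\ge-s}$ and $\V_{\ge-s}$, and
replace $P$ by $P^{-1}$. The series $L_\beta$ appear again by Lemma
\ref{l:dual}. The series $S^-_\beta$ appear because
$\chi(v^\vee,w^\vee)=-k(w)$ and $N_{w^\vee}=N_w$.

Fix $(\beta,m)$ and let $h=\beta\cdot A$. By (\ref{eq:periodic}),
$(-1)^{rn}\gamma_{w(\beta,m,n)}$ is the product of a linear function of $n$ and
a function of period $h$. The sum of $\gamma_{w(\beta,m,n)}P^n$ over all
$n\in\Z$ is therefore annihilated by $(1-Y^h)^2$, and so
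$$
(1-Y^h)^2S^+_\beta=(1-Y^h)^2S^-_\beta\ \in\ \Q[P,P^{-1}]((Q))\,.
$$
In a nonzero term of (\ref{eq:polar}), the positive integers
$h_i=\beta_i\cdot A$ have sum at most $K=\lfloor\eta(v)\cdot A/r\rfloor$. At a
primitive $l$-th root of unity, $\prod_i(1-Y^{h_i})^2$ vanishes to order at
most $2\lfloor K/l\rfloor$, which is the order of $R$. Hence it divides $R$,
and this finishes the proof.
\end{proof}

\section{Donaldson-Thomas invariants of arbitrary rank}

So far the rank has been fixed. We now use the involution $\Psi$, which takes
the type $(r,d)$ to the type $(d,r)$, to change it.

\subsection{Preservation of pairs}

Let $\Tc$ be $\V_{>s}$ or $\V_{\ge s}$. We divide the shifts of the semistable
sheaves $G\in\V$ into two classes. The class $\Dc^+(\Tc)$ consists of the
objects $G[i]$ with $i\ge0$ and the objects $G[-1]$ with $G\in\Tc$. The class
$\Dc^-(\Tc)$ consists of all the others.

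\begin{lemma} An object $E\in D(X)$ is a $\Tc$-pair of type $(r,d)$ if and only
if the following conditions hold:
\begin{enumerate}
\item Outside finitely many fibres, $E$ is a torsion-free sheaf, and it is
stable of rank $r$ and degree $d$ on the generic fibre.
\item $\Hom(\Dc^+(\Tc),E)=0$ and $\Hom(E,\Dc^-(\Tc))=0$.
\end{enumerate}
\label{l:criterion}
\end{lemma}
\begin{proof} A pair satisfies both conditions by its definition. Conversely,
condition 1 implies that the sheaves $\Hc^i(E)$ with $i\ne0$ and the torsion of
$\Hc^0(E)$ lie in $\V$. Apply condition 2 to the lowest and to the highest
cohomology sheaf. It gives $\Hc^i(E)=0$ for $i<0$ and for $i>1$. It then shows
that $\Hc^0(E)$ has no torsion, that $\Hc^1(E)\in\Tc$, and that
$\Hom(\Tc[-1],E)=0$.
\end{proof}

\begin{prop} Let $v$ be a class of type $(r,d)$, with $r$ and $d$ positive and
coprime, and assume that
$$
r+d>\eta(v)\cdot A\,.
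$$
Then $\Psi$ is a bijection between the $\V_{>d/r}$-pairs of class $v$ and the
$\V_{\ge r/d}$-pairs of class $\Psi(v)$. In particular $z(v)=z(\Psi(v))$.
\label{p:farey}
\end{prop}
\begin{proof} Let $E$ be a $\V_{>d/r}$-pair of class $v$. By Corollary
\ref{c:fibre}, $\Psi$ exchanges $\Dc^\pm(\V_{>d/r})$ with
$\Dc^\mp(\V_{\ge r/d})$. Hence $\Psi(E)$ satisfies condition 2 of Lemma
\ref{l:criterion}, and we have to prove condition 1.

A torsion-free sheaf is flat over the points of codimension at most one of $B$.
So there is an open set $U\subseteq B$, with finite complement, over which $E$
is a flat sheaf. Consider the points $b\in U$ such that the restriction $E_b$
has a quotient of negative degree. They form a closed subset, which is proper
because $d>0$. We claim that it is finite.

Otherwise it contains the generic point of an integral curve $C\subset B$. On
the fibre over that point, the last Harder-Narasimhan quotient of $E$ has rank
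$r'\ge1$ and degree $d'\le-1$. Let $G$ be the image of $\Hc^0(E)$ in this
quotient and let $E'$ be the kernel, which is a generically stable sheaf. We
have $\ch_1(G)=r'p^\ast C$ and $p_\ast\ch_2(G)=d'C$, so that
$$
\eta(E')=\eta(v)-(r'd-rd')\,C\,.
$$
Since $r'd-rd'\ge r+d$, this gives $\eta(E')\cdot A<0$, which contradicts Lemma
\ref{l:positive}.

After removing finitely many points from $U$, all the Harder-Narasimhan slopes
of every $E_b$ lie in $[0,+\infty]$. Since $\Oc_{X_b}^\vee\simeq\Oc_{X_b}[-2]$,
we have
$$
\Psi(E)\otimes^{\mathbf L}\Oc_{X_b}\simeq\Psi(E_b[-1])[1]\,,
$$
and this is a sheaf by Corollary \ref{c:fibre}. Thus $\Psi(E)$ is a flat sheaf
over $U$. On a general fibre it is semistable of rank $d$ and degree $r$, hence
stable and locally free. By flatness it is torsion-free, which proves condition
1.

The hypothesis is symmetric in $v$ and $\Psi(v)$, and the same argument applies
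in the other direction. We conclude because $\Psi$ is an involution.
\end{proof}

\subsection{Meromorphic functions and their expansions}

Let $\Rc$ be the ring of those series $\sum c_{m,n}q^my^n$, with rational
coefficients, which for all $t,K\in\Q$ have only finitely many terms with
$m+tn\le K$. These are the analytic functions of $y\ne0$ over the field
$\Q((q))$. By a \emph{meromorphic function} we mean an element of the field of
fractions of $\Rc$.

Let $t=a/r$ in lowest terms, with $r>0$. Choose $g=\mat radb\in\SL_2(\Z)$ and
make the change of variables
\begin{equation}
q=Q^rP^d\,,\qquad y=Q^aP^b\,,\qquad\text{so that}\qquad P=y^rq^{-a}\,.
\label{eq:variables}
\end{equation}
The rings
$$
\Rc_t=\Q[P,P^{-1}]((Q))\,,\qquad\Rc_t^\pm=\Q((P^{\pm1}))((Q))
$$
depend only on $t$, and $\Rc$ is the intersection of all the $\Rc_t$. Since
$\Rc_t^+$ is a field that contains $\Rc$, a meromorphic function $f$ has an
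\emph{expansion} $[f]_t\in\Rc_t^+$, which determines it. Thus one gives $q$ the
order $1$ and $y$ the order $t$, and expands the terms of order zero in
increasing powers of $y^rq^{-a}$.

Our denominators will be the following elements of $\Rc$:
$$
\vartheta(y)=\prod_{i\ge0}(1-yq^i)(1-y^{-1}q^{i+1})\,,\qquad
\vartheta_N=\prod_{j=1}^N\vartheta((-y)^j)^2\,.
$$

\subsection{The generating series in all ranks}

For $t\in\Q$ we put
$$
M_t=\prod_{n>0,\ m+tn\ge0}(1-(-y)^nq^m)^{-n\,e(X)}\ \in\ \Rc_t^+\,.
$$
The \emph{normalized curve counting series} of a class $\eta\in\Pic(B)$ is
$$
Z_\eta=M_0^{-1}\sum_{m,n}\DT(v(\eta,m,n))\,q^my^n\ \in\ \Rc_0^+\,.
$$
Its definition involves only the Hilbert schemes of curves on $X$. By Lemma
\ref{l:positive} we need only consider pseudo-effective classes $\eta$.

\begin{thm} Let $\eta\in\Pic(B)$ be pseudo-effective and let $N=\eta\cdot A$.
\begin{enumerate}
\item The series $\vartheta_NZ_\eta$ lies in $\Rc$. Thus $Z_\eta$ is the
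expansion at $t=0$ of a meromorphic function, which we also denote by $Z_\eta$.
\item For every $g=\mat radb\in\SL_2(\Z)$ with $r>0$, the Donaldson-Thomas
invariants of rank $r$, relative degree $d$ and base class $\eta$ are given by
$$
\sum_{m,n}\DT(g\cdot v(\eta,m,n))\,q^my^n=M_{a/r}\cdot[Z_\eta]_{a/r}\,.
$$
\end{enumerate}
\label{th:main}
\end{thm}
\begin{proof} For $g$ as in the statement and $t=a/r$, put
\begin{align*}
Z^+_t&=\sum_{m,n}z(g\cdot v(\eta,m,n))\,q^my^n\,,\\
Z^-_t&=\sum_{m,n}z\big((g\cdot v(\eta,m,n))^\vee\big)\,q^my^n\,.
\end{align*}
Two matrices with the same first row differ by a power of $T$ on the left, and
$z$ is invariant under twists. So these series depend only on $t$. By
(\ref{eq:shift}), the change of variables (\ref{eq:variables}) turns them into
the series $Z_v^\pm$ of the class $v=g\cdot v(\eta,0,0)$, whose base class is
$\eta$. In particular $Z_t^\pm\in\Rc_t^\pm$. Since $r(dm+bn)-d(rm+an)=n$,
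Corollary \ref{c:product} reads
\begin{equation}
\sum_{m,n}\DT(g\cdot v(\eta,m,n))\,q^my^n=M_t\,Z_t^+\,.
\label{eq:Mt}
\end{equation}
For $g=1$ this gives $Z_0^+=Z_\eta$.

We first compare the two series at one value of $t$. In the notation of
Proposition \ref{p:rational} we have $Y=(-y)^rq^{-a}$. Up to a monomial,
$1-Y^h$ is one of the factors of $\vartheta((-y)^{rh})$. Hence $R$ divides
$\vartheta_N$ in $\Rc_t$, and
\begin{equation}
\vartheta_NZ_t^+=\vartheta_NZ_t^-\ \in\ \Rc_t\,.
\label{eq:across}
\end{equation}

We now compare different values of $t$. Take $N'\ge\max(N,1)$ and list in
increasing order all the rational numbers with denominator at most $N'$. Two
consecutive terms $t=a/r$ and $t'=b/d$ of this Farey sequence satisfy
$$
rb-ad=1\,,\qquad r+d>N'\,.
$$
We may then use $g=\mat radb$ to compute $Z_t^+$, and
$\mat01{-1}0g=\mat db{-r}{-a}$ to compute $Z_{t'}^-$. Proposition
\ref{p:farey} applies to each class $g\cdot v(\eta,m,n)$ and gives
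\begin{equation}
Z_t^+=Z_{t'}^-\,,
\label{eq:between}
\end{equation}
coefficient by coefficient. The product of this series with $\vartheta_N$ is
the same in $\Rc_t^+$ and in $\Rc_{t'}^-$, because each of its coefficients is
given by the same finite sum.

By (\ref{eq:across}) and (\ref{eq:between}), the series $\vartheta_NZ_t^+$ is
constant along the Farey sequence. Since $N'$ is arbitrarily large, it equals
$\vartheta_NZ_\eta$ for every $t\in\Q$. It lies in every $\Rc_t$, hence in
$\Rc$, and this proves 1. Dividing by $\vartheta_N$ in the field $\Rc_t^+$ we
get $Z_t^+=[Z_\eta]_t$, and 2 follows from (\ref{eq:Mt}).
\end{proof}

By Proposition \ref{p:action}, the theorem covers every class whose rank is
positive and prime to its relative degree.

\begin{corol} Fix a base class $\eta$ with $N=\eta\cdot A>0$.
\begin{enumerate}
\item The invariants of any one coprime type $(r,d)$ determine those of every
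other coprime type.
\item If $t_1<t_2$ are consecutive among the fractions with denominator at most
$N$, then $[Z_\eta]_t$ is the same series for all $t\in[t_1,t_2)$.
\end{enumerate}
\end{corol}
\begin{proof} The first statement holds because any one expansion determines
$Z_\eta$. If the denominator of $t$ exceeds $N$, then $R=1$ in Proposition
\ref{p:rational}, so that $Z_t^+=Z_t^-$. Together with (\ref{eq:between}) this
gives the second.
\end{proof}

The theorem also says something about rank one. The following law was
conjectured in \cite{HKK}, and proved for reduced classes in \cite{OS}. When
$B=\mathbb P^2$ and $A$ is a line, $\vartheta_N$ is, up to a unit of $\Rc$, the
denominator predicted in \cite{HKK}.

\begin{corol} Let $j=\frac12(\eta^2-c\cdot\eta)$. Then
$Z_\eta(qy,q)=q^{-j}y^{-2j}Z_\eta(y,q)$.
\end{corol}
\begin{proof} The class $v(\eta,m,n)$ has
$$
\rho=(1,\ 0,\ c\cdot\eta-m)\,,\qquad
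\delta=(0,\ c-\eta,\ \tfrac12(c\cdot\eta-c^2)-n)\,.
$$
By (\ref{eq:action}), the matrix $g=\mat1101$ acts as $\Phi T^{-1}\Phi^{-1}$,
which sends $(\rho,\delta)$ to
$(\rho+\lambda^{-1}\delta,\lambda^{-1}\delta)$. After a twist by $\eta-c$ we
find
$$
g\cdot v(\eta,m,n)=v(\eta,m+n+j,n+2j)\,.
$$
Theorem \ref{th:main} then shows that $Z_\eta(y,q)$ and
$q^jy^{-2j}Z_\eta(y/q,q)$ have the same expansion at $t=1$.
\end{proof}

\begin{remark} Toda's count of curves in the fibres (\cite{To1}) gives
$Z_0=\prod_{m>0}(1-q^m)^{-e(B)}$. For the base class zero, the generating
series in any rank is therefore the infinite product
$$
M_{a/r}\cdot\prod_{m>0}(1-q^m)^{-e(B)}\,.
$$
For any base class, the Chern classes are found from (\ref{eq:action}). For
instance, if $g=\mat2111$, then $g\cdot v(\eta,m,n)$ is the class of rank two
with
\begin{gather*}
c_1=\Theta+p^\ast(c-\eta)\,,\qquad p_\ast c_2=c\,,\qquad\chi=1+c^2-m-n\,,\\
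c_2\cdot\Theta=2m+n+\tfrac12(\eta^2-3c\cdot\eta)-c^2\,.
\end{gather*}
Its invariant is the coefficient of $q^my^n$ in $M_{1/2}\cdot[Z_\eta]_{1/2}$.
\end{remark}

\begin{remark} The expansions do change at non-integral values of $t$. Let
$\ell\subset B$ be a $(-1)$-curve, and take $\eta=2\ell$ and $t=1/2$. Since
$\ell$ spans an extremal ray of the pseudo-effective cone, (\ref{eq:polar})
reduces to
$$
Z^\pm_{1/2}=L_0+L_{-\ell}\,S_\ell^\pm\,.
$$
Here $L_{-\ell}$ is a monomial times $\prod_{m>0}(1-q^m)^{-e(B)}$, which is a
unit of $\Rc_{1/2}$. The only effective curve of class
$\Theta\cdot p^\ast\ell$ is the copy of $\ell$ in the section, and its normal
bundle is $\Oc(-1)^2$. Hence $N_{w(\ell,0,n)}=1$ for all $n$, so that
$S^+_\ell\ne S^-_\ell$ and $Z^+_{1/2}\ne Z^-_{1/2}$. Thus $Z_{2\ell}$ has poles
on the circle $|y|=|q|^{1/2}$, and they come from modifications of sheaves of
rank two along curves that lie over $\ell$.
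\end{remark}

\end{document}
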